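\documentclass[10pt, reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Hn}{\mathbb{H}}
\newcommand{\fr}{\mathfrak}
\newcommand{\om}{\omega}
\newcommand{\al}{\alpha}
\newcommand{\Gg}{\mathsf{G}}
\newcommand{\Lg}{\mathsf{L}}
\newcommand{\Kg}{\mathsf{K}}
\newcommand{\Rg}{\mathsf{R}}
\newcommand{\Sg}{\mathsf{S}}
\newcommand{\Tg}{\mathsf{T}}
\DeclareMathOperator{\SO}{\mathsf{SO}}
\DeclareMathOperator{\Sp}{\mathsf{Sp}}
\DeclareMathOperator{\SU}{\mathsf{SU}}
\DeclareMathOperator{\U}{\mathsf{U}}
\DeclareMathOperator{\Sl}{\mathsf{SL}}
\DeclareMathOperator{\Gl}{\mathsf{GL}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\Ker}{\mathsf{Ker}}
\newcommand{\dd}{\mathrm{d}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
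\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corol}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{rem}[theorem]{Remark}

\begin{document}

\title[Compact locally homogeneous symplectic manifolds]{The local structure of compact locally homogeneous symplectic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that if a compact manifold is locally modelled on a homogeneous symplectic manifold $\Gg/\Lg$, then the model is the product of a flag domain of a Levi factor of $\Gg$ and a symplectic orbit of the radical. The groups are arbitrary and completeness is not assumed. We deduce that a compact symplectic locally symmetric space is locally the product of a pseudo-Hermitian and a nilpotent symmetric space, and that compact locally homogeneous quaternionic pseudo-K\"ahler manifolds of non-zero scalar curvature are locally symmetric.
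\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Chrysikos and Gregorovi\v{c} \cite{CG} have classified the symmetric spaces carrying an invariant torsion-free $\SO^*(2n)\Sp(1)$-structure, the so-called \textsf{qs-H symmetric spaces}. All of them are symplectic. Besides the flat model and three simple families, their list contains spaces in which a Levi factor and the radical are coupled non-trivially, much as in a cotangent bundle. It is natural to ask which of these geometries live on compact manifolds. In this paper we study that question for all homogeneous symplectic manifolds at once.

Let $X=\Gg/\Lg$ be a homogeneous space with an invariant symplectic form $\om$. A manifold is \textsf{locally modelled} on $X$ if it has an atlas with values in $X$ whose transition maps come from $\Gg$. We do not require it to be a quotient of $X$. By a \textsf{flag domain of equal rank} we mean the adjoint orbit of an elliptic element $y$ of a real semisimple Lie algebra, such that every simple ideal in which $y$ has a non-zero component possesses a compact Cartan subalgebra. We equip it with its Kirillov--Kostant--Souriau form. Points, compact flag manifolds, Hermitian symmetric spaces and period domains are of this kind. Our main result is the following.

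\begin{theorem}\label{THM1}
Suppose that a compact manifold is locally modelled on a homogeneous symplectic manifold $(X=\Gg/\Lg,\om)$, where $\Gg$ acts effectively. Then there is a Levi decomposition $\fr{g}=\fr{s}\ltimes\fr{r}$ with the following properties.
\begin{itemize}
\item[(1)] $\om(\fr{s},\fr{r})=0$. Consequently, the universal cover of $X$ is equivariantly a symplectic product
\[
\widetilde{X}=\mathcal{O}\times Y
\]
of an orbit $\mathcal{O}$ of the Levi factor and an orbit $Y$ of the radical. The radical acts trivially on $\mathcal{O}$, and the Levi factor fixes a point of $Y$.
\item[(2)] $\mathcal{O}$ is a flag domain of equal rank.
\item[(3)] If $\Lg$ has finitely many components and $\dim Y=2j$, then the class of $(\om|_{\fr{r}})^{j}$ in $H^{2j}(\fr{r})$ is non-zero.
\end{itemize}
\end{theorem}

A symplectic symmetric space need not be the product of a semisimple and a solvable one, as the spaces of \cite{CG} show. For the models of compact manifolds this is true, and the solvable factor is even nilpotent.

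\begin{theorem}\label{THM2}
Let $(M,\om)$ be a compact symplectic manifold with a torsion-free connection $\nabla$ such that $\nabla\om=0$ and $\nabla R=0$. Then $(M,\om,\nabla)$ is locally a product of pseudo-Hermitian symmetric spaces of simple groups with compact Cartan subgroups and a symplectic symmetric space with nilpotent transvection group.
\end{theorem}

In particular, none of the non-flat, non-semisimple spaces of \cite{CG} is the local model of a compact manifold, see Corollary \ref{cor_qsH}. Applied to twistor spaces, Theorem \ref{THM1} also gives a metric counterpart of \cite[Theorem 1.1]{CG}, which asserts that homogeneous qs-H manifolds are symmetric.

\begin{theorem}\label{THM3}
A compact locally homogeneous quaternionic pseudo-K\"ahler manifold of dimension $4n\geq 8$, of any signature and of non-zero scalar curvature, is locally symmetric.
\end{theorem}

Several special cases of Theorem \ref{THM1} are known. Zwart and Boothby \cite{ZB} proved that a compact \emph{homogeneous} symplectic manifold is the product of a flag manifold and a solvmanifold. Chu \cite{Chu} proved that a unimodular symplectic Lie group is solvable; this is the situation of trivial isotropy. For semisimple $\Gg$, Benoist and Labourie \cite{BL} showed that the centre of $\Lg$ must be compact, and Morita \cite{M18,M19} later found finer obstructions. In the non-reductive setting, Morita \cite{M17} excluded the coadjoint orbits of solvable algebraic groups. To our knowledge, no structure theorem was available for a general group $\Gg$ with non-compact isotropy. In definite signature, Theorem \ref{THM3} belongs to the work of Alekseevsky \cite{Al} and Alekseevsky--Cort\'es \cite{AC97}. Compactness cannot be dropped there, because of the non-symmetric Alekseevsky spaces.

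We start from the method of Kobayashi--Ono \cite{KO}, Benoist--Labourie and Morita: once the structure group is reduced to a compact subgroup, the volume form must remain non-trivial in relative Lie algebra cohomology. Our contribution is a dimension count which shows that this single condition forces the orbits of the radical to be symplectic. The conditions we obtain are necessary ones. We do not decide which flag domains with non-compact isotropy, or which solvable factors, actually occur. The first of these problems is closely tied to Kobayashi's problem on compact quotients, see \cite{KY,KMT}.

The paper is arranged as follows. Section \ref{sec2} fixes the geometric setting and lists the results from Lie theory that we use. In Section \ref{sec3} we attach to a compact locally homogeneous symplectic manifold an algebraic object, which we call an \textsf{essential triple}. Section \ref{sec4} treats semisimple essential triples. Section \ref{sec5} treats the general ones and proves Theorem \ref{THM1}. Theorems \ref{THM2} and \ref{THM3} are proved in Sections \ref{sec6} and \ref{sec7}, respectively.

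\section{The structure of locally homogeneous symplectic manifolds}\label{sec2}

Manifolds are connected and have no boundary. Lie algebras are real and finite-dimensional. Our sign convention for a linear form $\beta$ on a Lie algebra is $\dd\beta(x,x')=-\beta([x,x'])$. The kernel of a closed $2$-form is a subalgebra.

\subsection{Generalities on symplectic models}
It is convenient to use the language of Cartan geometries, for which we refer to \cite[Section 1.5]{CS}.

\begin{defi}\label{def_model}
A \textsf{symplectic model} $(\fr{g},\Lg,\om)$ consists of the following data.
\begin{itemize}
\item[(1)] A Lie algebra $\fr{g}$ and a Lie group $\Lg$ whose Lie algebra $\fr{l}$ is a subalgebra of $\fr{g}$ containing no non-zero ideal of $\fr{g}$.
\item[(2)] An action of $\Lg$ on $\fr{g}$ by automorphisms, which extends the adjoint action of $\Lg$ and has derivative $\ad|_{\fr{l}}$.
\item[(3)] A closed $\Lg$-invariant form $\om\in\Lambda^2\fr{g}^*$ with $\Ker\om=\fr{l}$.
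\end{itemize}
A manifold $M$ is \textsf{locally modelled} on $(\fr{g},\Lg,\om)$ if it carries a principal $\Lg$-bundle $P$ with a Cartan connection $\kappa\in\Omega^1(P,\fr{g})$ satisfying $\dd\kappa+\frac12[\kappa,\kappa]=0$.
\end{defi}

In this situation $\om(\kappa,\kappa)$ descends to a symplectic form on $M$, which we also denote by $\om$. A manifold with a $(\Gg,\Gg/\Lg)$-atlas is an example, since the bundles $\Gg\to\Gg/\Lg$ and their Maurer--Cartan forms glue. So is a locally homogeneous affine connection with a parallel symplectic form. There $\fr{g}$ is the algebra of germs of infinitesimal automorphisms, and $P$ is the bundle of frames in which $\om$, the torsion, the curvature and all their covariant derivatives have prescribed components. The group $\Lg$ is then real algebraic, so it has finitely many components. The next lemma shows that this last property can always be arranged.

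\begin{lem}\label{enlarge}
Let $M$ be locally modelled on $(\fr{g},\Lg,\om)$. Then $M$ is also locally modelled on some $(\fr{g}',\Lg',\om')$, where $\Lg'$ has finitely many components, $\fr{g}$ is an ideal of $\fr{g}'$, and $\om'|_{\fr{g}}=\om$.
\end{lem}
\begin{proof}
Let $\Lg'$ be the real algebraic group of all automorphisms of $\fr{g}$ which preserve $\om$. It preserves $\fr{l}$, and $\ad:\fr{l}\to\fr{l}'$ is injective. The elements $(\ad x,-x)$ with $x\in\fr{l}$ form an ideal of $\fr{l}'\ltimes\fr{g}$. Let $\fr{g}'$ be the quotient by this ideal. It contains $\fr{g}$ as an ideal and $\fr{l}'$ as a subalgebra, with $\fr{g}+\fr{l}'=\fr{g}'$ and $\fr{g}\cap\fr{l}'=\fr{l}$. An ideal of $\fr{g}'$ contained in $\fr{l}'$ meets $\fr{g}$ trivially. Hence it acts trivially on $\fr{g}$ and is zero.

Let $\om'$ be the pull-back of $\om$ under $\fr{g}'\to\fr{g}'/\fr{l}'=\fr{g}/\fr{l}$. It is $\Lg'$-invariant, and it is closed because $\dd\om'$ is $\fr{l}'$-horizontal and vanishes on $\fr{g}$. Finally, $\kappa$ extends to a Cartan connection on $P\times_{\Lg}\Lg'$, see \cite[1.5.15]{CS}. The extension is flat because $\fr{g}\to\fr{g}'$ is a homomorphism.
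\end{proof}

\subsection{Facts from Lie theory}\label{facts}
An element $x\in\fr{g}$ is \textsf{elliptic} if $\ad x$ is semisimple with imaginary eigenvalues. By a \textsf{torus} of $\fr{g}$ we mean an abelian subalgebra of elliptic elements.

Suppose that a torus $\fr{t}$ normalizes a semisimple subalgebra $\fr{s}$. Each $x\in\fr{t}$ acts on $\fr{s}$ as some $x_{\fr{s}}\in\fr{s}$, which is elliptic and commutes with $x$. The differences $x-x_{\fr{s}}$ form a torus $\fr{a}$ centralizing $\fr{s}$. Thus
\begin{equation}\label{splus}
\fr{s}+\fr{t}=\fr{s}\oplus\fr{a}\,,
\end{equation}
and this subalgebra acts completely reducibly on $\fr{g}$.

We write $C^*(\fr{g},\fr{k})$ for the complex of $\fr{k}$-invariant forms on $\fr{g}$ killed by contraction with the subalgebra $\fr{k}$, and $H^*(\fr{g},\fr{k})$ for its cohomology. On a semisimple algebra with Killing form $B$ we set $\om_y:=\dd B(y,\cdot)$. The rank of $\om_y$ equals that of $\ad y$. We shall use the following classical results.
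\begin{itemize}
\item[(F1)] A group of automorphisms which acts completely reducibly on $\fr{g}$ preserves a Levi factor \cite{Mos}. Hence a semisimple subalgebra $\fr{q}_0$ normalized by a torus $\fr{t}$ lies in a $\fr{t}$-invariant Levi factor. To see this, apply the first statement to the group generated by $\exp\ad(\fr{q}_0+\fr{t})$.
\item[(F2)] Let $\fr{b}$ be a subalgebra of a semisimple algebra $\fr{s}$. Let $\fr{p}$ be its algebraic hull and $\fr{u}$ the largest ideal of $\fr{p}$ consisting of $\ad_{\fr{s}}$-nilpotent elements. Then $[\fr{p},\fr{p}]=[\fr{b},\fr{b}]$ and $B(\fr{p},\fr{u})=0$. Every subalgebra of $\fr{p}$ which acts completely reducibly on $\fr{s}$ lies in a reductive algebraic subalgebra $\fr{c}$ with $\fr{p}=\fr{c}\ltimes\fr{u}$, and $B$ is non-degenerate on $\fr{c}$ \cite{Mos}.
\item[(F3)] In the situation of (F2), $\fr{p}$ lies in a parabolic subalgebra whose nilradical contains $\fr{u}$ \cite{BT}. In particular, $\fr{p}$ is parabolic if $\fr{p}^{\perp}=\fr{u}$.
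\item[(F4)] Let $\fr{t}$ be a maximal torus of a semisimple algebra $\fr{s}$. The Chern--Weil homomorphism $\C[\fr{t}_{\C}]\to H^*(\fr{s},\fr{t})\otimes\C$ sends $B(y,\cdot)$ to $[\om_y]$, for $y\in\fr{t}$. It kills the restrictions of the homogeneous invariant polynomials on $\fr{s}$ of positive degree \cite{Car}.
\end{itemize}

\section{Essential triples}\label{sec3}

Compactness will be used only through the following notion.

\begin{defi}
Let $\om$ be a closed $2$-form of rank $2n$ on a Lie algebra $\fr{g}$, and let $\fr{t}\subset\Ker\om$ be a torus of $\fr{g}$. The triple $(\fr{g},\fr{t},\om)$ is \textsf{essential} if $[\om]^n\neq0$ in $H^{2n}(\fr{g},\fr{t})$.
\end{defi}

The next proposition is the argument of \cite{BL,M17}, specialized to the symplectic volume.

\begin{prop}\label{essential}
Let a compact manifold $M$ be locally modelled on $(\fr{g},\Lg,\om)$, where $\Lg$ has finitely many components. Let $\Tg$ be a maximal compact torus of $\Lg$. Then $(\fr{g},\fr{t},\om)$ is essential.
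\end{prop}
\begin{proof}
Let $\Kg\supset\Tg$ be a maximal compact subgroup of $\Lg$. Since $\Lg/\Kg$ is contractible, $P$ has a reduction $P_{\Kg}\subset P$ to $\Kg$. The form $\om^n$ is a volume form on the finite cover $P_{\Kg}/\Kg^0$ of $M$, so it is not exact there. By the splitting principle, its pull-back to $P_{\Kg}/\Tg$ is not exact either. As $\kappa$ is flat, $\gamma\mapsto\gamma(\kappa,\dots,\kappa)$ is a chain map $C^*(\fr{g},\fr{t})\to\Omega^*(P_{\Kg}/\Tg)$. It sends $\om^n$ to this pull-back.
\end{proof}

We now distribute the class $[\om]^n$ over the two factors of a semidirect product, in the spirit of the Hochschild--Serre theorem \cite{HS}. We write $\fr{g}^{\fr{f}}$ for the centralizer of $\fr{f}$ in $\fr{g}$.

\begin{lem}\label{split}
Let $(\fr{g},\fr{t},\om)$ be an essential triple with $\rk\om=2n$. Let $\fr{g}=\fr{f}\ltimes\fr{i}$, where $\fr{i}$ is an ideal and $\fr{f}\supset\fr{t}$ is a subalgebra. Assume that $\fr{f}$ acts completely reducibly on $\fr{g}$ and that $\om(\fr{f},\fr{g}^{\fr{f}})=0$. Put $2j=\rk\om|_{\fr{i}}$. Then there is $k\leq j$ such that
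\[
[\om|_{\fr{i}}]^k\neq0\ \text{ in } H^*(\fr{i})\,,\qquad
[\om|_{\fr{f}}]^{n-k}\neq0\ \text{ in } H^*(\fr{f},\fr{t})\,.
\]
\end{lem}
\begin{proof}
The algebra $\fr{f}$ acts completely reducibly on $\Lambda^*\fr{g}^*$, and trivially on its cohomology. Hence $\om=\om_0+\dd\beta$, where $\om_0$ is closed and $\fr{f}$-invariant and $\beta\in\fr{f}\cdot\fr{g}^*$. Closed $1$-forms are $\fr{g}$-invariant, so $\dd$ is injective on $\fr{f}\cdot\fr{g}^*$. Since $\dd\beta$ is $\fr{t}$-invariant, so is $\beta$.

For $x\in\fr{f}$ the $1$-form $\om_0(x,\cdot)$ is closed, so it vanishes on $[\fr{f},\fr{g}]$. For $v\in\fr{g}^{\fr{f}}$ we have $\om_0(x,v)=\om(x,v)+\beta([x,v])=0$. As $\fr{g}=\fr{g}^{\fr{f}}\oplus[\fr{f},\fr{g}]$, we conclude that $\om_0\in C^2(\fr{g},\fr{f})$. In particular $\om|_{\fr{f}}=\dd(\beta|_{\fr{f}})$.

Let $\pi:\fr{g}\to\fr{f}$ be the projection. The form $\beta-\pi^*(\beta|_{\fr{f}})$ is $\fr{t}$-invariant and vanishes on $\fr{t}$. Therefore
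\[
[\om]=[\om_0]+\pi^*[\om|_{\fr{f}}]\quad\text{in } H^2(\fr{g},\fr{t})\,.
\]
Expanding the $n$-th power, we find $k$ with $[\om_0]^k\neq0$ and $[\om|_{\fr{f}}]^{n-k}\neq0$. The class $[\om_0]^k$ comes from $H^*(\fr{g},\fr{f})$. Restriction to $\fr{i}$ identifies $C^*(\fr{g},\fr{f})$ with $C^*(\fr{i})^{\fr{f}}$, which is a direct summand of the complex $C^*(\fr{i})$. Thus $[\om|_{\fr{i}}]^k=[\om_0|_{\fr{i}}]^k\neq0$ in $H^*(\fr{i})$, and this forces $k\leq j$.
\end{proof}

\section{The semisimple case}\label{sec4}

On a semisimple algebra $\fr{s}$ every closed $2$-form equals $\om_y$ for a unique $y\in\fr{s}$. Its kernel is the centralizer $\fr{z}(y)$. The first claim in the proof below is close to \cite{BL}. The second uses the parity of invariant polynomials under a Cartan involution, as does Morita's criterion \cite{M19}. We give a direct argument.

\begin{prop}\label{semisimple}
Let $(\fr{s},\fr{t},\om_y)$ be an essential triple with $\fr{s}$ semisimple. Then $y$ is elliptic, and every simple ideal in which $y$ has a non-zero component possesses a compact Cartan subalgebra.
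\end{prop}
\begin{proof}
Put $2N=\rk\ad y$. Let $y=y_e+y_h+y_n$ be the decomposition of $y$ into commuting elliptic, hyperbolic and nilpotent parts. All three commute with $\fr{t}$.

\smallskip
\noindent{\bf Claim 1:} {\it We have $[\om_y]=[\om_{y_e}]$ in $H^2(\fr{s},\fr{t})$, $\fr{z}(y)=\fr{z}(y_e)$, and $y_n=0$.}

\noindent{\it Proof.} For $x\in\fr{t}$, the operator $\ad y_n\circ\ad x$ is nilpotent and $\ad y_h\circ\ad x$ has imaginary eigenvalues. Both are real, so both are traceless. Hence $B(y-y_e,\cdot)\in C^1(\fr{s},\fr{t})$, which gives the first assertion. It follows that $\om_{y_e}^N\neq0$, that is, $\rk\ad y_e\geq\rk\ad y$. Since $\fr{z}(y)\subset\fr{z}(y_e)$, the two centralizers agree. So $y_n$ lies in the centre of $\fr{z}(y_e)$, which consists of semisimple elements. \hfill$\square$

\smallskip
Choose a maximal torus $\fr{h}^+$ containing $\fr{t}$ and $y_e$, and a Cartan involution $\theta$ fixing $\fr{h}^+$. The centralizer of $\fr{h}^+$ is a Cartan subalgebra $\fr{h}=\fr{h}^+\oplus\fr{h}^-$, where $\theta=\pm1$ on $\fr{h}^{\pm}$. No root vanishes on $\fr{h}^+$. The class $[\om_{y_e}]^N$ is non-zero in $H^*(\fr{s},\fr{h}^+)$, because its image in $H^*(\fr{s},\fr{t})$ is non-zero.

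\smallskip
\noindent{\bf Claim 2:} {\it Every root $\al$ with $\al(y_e)\neq0$ vanishes on $\fr{h}^-$.}

\noindent{\it Proof.} We complexify $\fr{h}$ and $\fr{h}^{\pm}$ without changing notation. Let $W$ be the Weyl group, and let $W'$ be the Weyl group of the roots vanishing on $y_e$. Both are normalized by $\theta$. Choose homogeneous free generators $f_1,\dots,f_r$ of $\C[\fr{h}]^W$ and $g_1,\dots,g_r$ of $\C[\fr{h}]^{W'}$, each of them even or odd under $\theta$. Counting positive roots gives
\[
\textstyle\sum_i\deg f_i-\sum_i\deg g_i=N\,.
\]
At a point of $\fr{h}^+$, the differential of an even polynomial vanishes on $\fr{h}^-$, and that of an odd polynomial vanishes on $\fr{h}^+$. Since $\fr{h}^+$ contains regular points, each of the two families has exactly $\dim\fr{h}^+$ even members. Let $N_+$ and $N_-$ be the contributions of the even and of the odd generators to the displayed difference, so that $N=N_++N_-$.

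Odd polynomials vanish on $\fr{h}^+$. The restriction $A$ of $\C[\fr{h}]^{W'}$ to $\fr{h}^+$ is therefore the polynomial ring on the even $g_i$. The even $f_i$ have no common zero in $\fr{h}^+\setminus\{0\}$, so they form a homogeneous system of parameters in $A$. Thus the quotient of $A$ by the ideal they generate has Poincar\'e series
\[
\prod_{f_i\ \mathrm{even}}(1-q^{\deg f_i})\Big/\prod_{g_i\ \mathrm{even}}(1-q^{\deg g_i})\,,
\]
which is a polynomial of degree $N_+$. The linear form $B(y_e,\cdot)$ belongs to $A$. By (F4), its $N$-th power is not in this ideal. Hence $N\leq N_+$, that is, $N_-\leq0$.

Suppose now that $\al(y_e)\neq0$ and $\al|_{\fr{h}^-}\neq0$. For $x\in\fr{h}^+$, let $D_f(x)$ be the determinant of the differentials at $x$ of the odd $f_i$, restricted to $\fr{h}^-$. Define $D_g(x)$ in the same way. By the chain rule $D_f=J\cdot D_g$, where $J$ is a non-zero homogeneous polynomial of degree $N_-$.

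No root of $W'$ is proportional to $\al$ on $\fr{h}^+$, since $\al(y_e)\neq0$. So there is a $W'$-regular point $x\in\fr{h}^+$ with $\al(x)=0$, and there $D_g(x)\neq0$. This point is fixed by the reflections in $\al$ and in $\theta\al$. Hence every $\dd f_i(x)$ kills the non-zero vector $H_\al-\theta H_\al\in\fr{h}^-$, where $H_\al$ is the coroot. Thus $D_f(x)=0$ and $J(x)=0$. This gives $N_->0$, a contradiction. \hfill$\square$

\smallskip
By Claim 2, $\fr{h}^-$ centralizes the root spaces with $\al(y_e)\neq0$. These generate the complexification of the sum of the simple ideals in which $y_e$ has a non-zero component. So the part of $\fr{h}$ in each such ideal is compact. Finally, $y_h$ is hyperbolic and central in $\fr{z}(y_e)$, so it lies in $\fr{h}^-$. It therefore has no component in these ideals. It has none in the remaining ideals either, because they are contained in $\fr{z}(y_e)$. Hence $y=y_e$.
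\end{proof}

\begin{rem}
Proposition \ref{semisimple} is sharp. Let $\fr{t}$ be a compact Cartan subalgebra and $y\in\fr{t}$. Then $H^*(\fr{s},\fr{t})$ is the cohomology of the full flag manifold of the compact form. The class $[\om_y]$ is the pull-back of a symplectic class on a partial flag manifold of dimension $2N$. Hence $(\fr{s},\fr{t},\om_y)$ is essential.
\end{rem}

\section{The non-semisimple case}\label{sec5}

We come to the central step, which separates the radical from a Levi factor.

\begin{theorem}\label{main}
Let $(\fr{g},\fr{t},\om)$ be an essential triple such that $\fr{l}=\Ker\om$ contains no non-zero ideal. Let $\fr{r}$ be the radical of $\fr{g}$. Then there is a Levi factor $\fr{s}$ such that:
\begin{itemize}
\item[(1)] $\om(\fr{s},\fr{r})=0$;
\item[(2)] $\om|_{\fr{s}}=\om_y$, where $y$ satisfies the conclusions of Proposition {\rm\ref{semisimple}};
\item[(3)] $[\om|_{\fr{r}}]^j\neq0$ in $H^*(\fr{r})$, where $2j=\rk\om|_{\fr{r}}$.
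\end{itemize}
\end{theorem}
\begin{proof}
Let $2n=\rk\om$. The torus $\fr{t}$ need not lie in a Levi factor, so we first replace $\fr{r}$ by a slightly smaller ideal. Choose a subspace $\fr{i}$ with $[\fr{g},\fr{r}]\subset\fr{i}\subset\fr{r}$ which is complementary, modulo $[\fr{g},\fr{r}]$, to $(\fr{t}+[\fr{g},\fr{g}])\cap\fr{r}$ in $\fr{r}$. It is a solvable ideal of $\fr{g}$.

\smallskip
\noindent{\bf Claim 1:} {\it For every $\fr{t}$-invariant Levi factor $\fr{s}$, the subalgebra $\fr{f}=\fr{s}+\fr{t}$ and the ideal $\fr{i}$ satisfy the hypotheses of Lemma {\rm\ref{split}}.}

\noindent{\it Proof.} Write $\fr{f}=\fr{s}\oplus\fr{a}$ as in \eqref{splus}. It acts completely reducibly, and $\fr{a}\subset\fr{r}$ because $\fr{a}$ centralizes $\fr{s}$. Let $v\in\fr{g}^{\fr{f}}$. Since $\om$ is closed, $\om([\fr{s},\fr{s}],v)=0$. Also $\om(\fr{t},v)=0$. Hence $\om(\fr{f},\fr{g}^{\fr{f}})=0$.

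We have $(\fr{t}+[\fr{g},\fr{g}])\cap\fr{r}=\fr{a}+[\fr{g},\fr{r}]$. Therefore $\fr{r}=\fr{a}+\fr{i}$ and $\fr{a}\cap\fr{i}=\fr{a}\cap[\fr{g},\fr{r}]$. If $z$ lies in this intersection, then $\ad z$ is both semisimple and nilpotent, so $z$ is central. Then $\om(z,\cdot)$ vanishes on $[\fr{g},\fr{g}]$, since $\om$ is closed, and on $\fr{g}^{\fr{f}}$, since $z\in\fr{f}$. So $\R z$ is an ideal contained in $\fr{l}$, and $z=0$. Thus $\fr{g}=\fr{f}\ltimes\fr{i}$. \hfill$\square$

\smallskip
Since $\fr{i}$ is an ideal and $\om$ is closed,
\[
\fr{q}:=\{x\in\fr{g}:\om(x,\fr{i})=0\}
\]
is a subalgebra. It contains $\fr{l}$. Put
\[
2j=\rk\om|_{\fr{i}}\,,\qquad 2e=\rk\om|_{\fr{q}}\,,\qquad d=\dim\fr{g}/(\fr{q}+\fr{i})\,.
\]
The images of $\fr{i}$ and $\fr{q}$ in the symplectic vector space $\fr{g}/\fr{l}$ are each other's orthogonal spaces, and they meet in dimension $d$. Their dimensions are therefore $2j+d$ and $2e+d$. Hence
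\begin{equation}\label{count}
n=j+d+e\,.
\end{equation}

By (F1), we may choose a $\fr{t}$-invariant Levi factor $\fr{q}_0$ of $\fr{q}$, and then a $\fr{t}$-invariant Levi factor $\fr{s}\supset\fr{q}_0$ of $\fr{g}$. We identify $\fr{s}$ with $\fr{g}/\fr{r}$ and write $\bar{\fr{t}}$ for the image of $\fr{t}$ in $\fr{s}$. Let $\om|_{\fr{s}}=\om_{y}$. The element $y$ commutes with $\bar{\fr{t}}$. As $\om(\fr{f},\fr{a})=0$, the form $\om|_{\fr{f}}$ is the pull-back of $\om_y$ under $\fr{f}\to\fr{s}$. By Claim 1 and Lemma \ref{split}, there is $k\leq j$ with
\begin{equation}\label{nonzero}
[\om|_{\fr{i}}]^k\neq0\ \text{ in }H^*(\fr{i})\,,\qquad [\om_y]^{n-k}\neq0\ \text{ in }H^*(\fr{s},\bar{\fr{t}})\,.
\end{equation}
Suppose that $y'\in\fr{s}_{\C}$ commutes with $\bar{\fr{t}}$ and that $B(y'-y,\bar{\fr{t}})=0$. Then $\om_{y'}$ and $\om_y$ are cohomologous in $C^*(\fr{s},\bar{\fr{t}})\otimes\C$, so $\om_{y'}^{n-k}\neq0$. By \eqref{count}, every such $y'$ satisfies
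\begin{equation}\label{rank}
\rk\ad y'\geq 2(n-j)=2d+2e\,.
\end{equation}

\smallskip
\noindent{\bf Claim 2:} {\it We have $d=0$.}

\noindent{\it Proof.} Let $\fr{b}$ be the image of $\fr{q}$ in $\fr{s}$. It has codimension at most $d$, it contains $\bar{\fr{t}}$, and $\fr{q}_0$ is a Levi factor of it. By (F2), its algebraic hull is $\fr{p}=\fr{c}\ltimes\fr{u}$ with $\fr{c}\supset\fr{q}_0+\bar{\fr{t}}$. The Levi factors of $\fr{p}$ and of $\fr{b}$ have the same dimension, so $[\fr{c},\fr{c}]=\fr{q}_0$. Decompose $\fr{s}=\fr{c}\oplus\fr{c}^{\perp}$ with respect to $B$. The subspace $\fr{u}\subset\fr{c}^{\perp}$ is totally isotropic, so $2\dim\fr{u}\leq\dim\fr{c}^{\perp}$. Consequently,
\begin{equation}\label{perp}
\dim\fr{c}^{\perp}\leq2(\dim\fr{c}^{\perp}-\dim\fr{u})=2\dim\fr{s}/\fr{p}\leq2d\,.
\end{equation}

Let $y'$ be the component of $y$ in $\fr{c}$. Since $\bar{\fr{t}}\subset\fr{c}$, the inequality \eqref{rank} applies to $y'$. The operator $\ad y'$ preserves $\fr{c}$ and $\fr{c}^{\perp}$. Its rank on $\fr{c}$ is the rank of $\om_{y'}|_{\fr{c}}=\om_y|_{\fr{c}}$. The centre of $\fr{c}$ lies in the kernel of this form, so
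\begin{equation}\label{rankc}
\rk(\ad y'|_{\fr{c}})=\rk\om|_{\fr{q}_0}\leq\rk\om|_{\fr{q}}=2e\,.
\end{equation}
Comparing with \eqref{rank}, we get $\dim\fr{c}^{\perp}\geq2d$. Thus equality holds throughout \eqref{perp}. In particular $\dim\fr{u}=d=\dim\fr{s}/\fr{p}$, so that $\fr{p}^{\perp}=\fr{u}$. By (F3), $\fr{p}$ is parabolic, with Levi subalgebra $\fr{c}$ and nilradical $\fr{u}$.

Assume that $d>0$, and let $h$ be the grading element of $\fr{p}$ in the centre of $\fr{c}$. Then $\ad h$ is diagonalizable over $\R$ and invertible on $\fr{c}^{\perp}\neq0$. As $h$ is hyperbolic and commutes with $\bar{\fr{t}}$, we have $B(h,\bar{\fr{t}})=0$. Hence \eqref{rank} applies to $y'+\tau h$ for every $\tau\in\C$. On $\fr{c}$ this element acts as $y'$ does. Its determinant on $\fr{c}^{\perp}_{\C}$ is a polynomial in $\tau$ of degree $2d>0$. At a root of this polynomial, \eqref{rankc} yields $\rk\ad(y'+\tau h)<2e+2d$. This contradicts \eqref{rank}. \hfill$\square$

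\smallskip
By Claim 2, $\fr{q}$ maps onto $\fr{g}/\fr{r}$. Thus $\fr{q}_0=\fr{s}$, and $\fr{f}=\fr{s}+\fr{t}\subset\fr{q}$. In other words, $\om(\fr{f},\fr{i})=0$. Together with $\om(\fr{f},\fr{a})=0$, this gives $\fr{a}\subset\fr{l}$ and $\om(\fr{s},\fr{r})=0$, which proves (1).

It follows that $\rk\om|_{\fr{r}}=2j$ and $\rk\om_y=2(n-j)$, so $k=j$ in \eqref{nonzero}. Hence $(\fr{s},\bar{\fr{t}},\om_y)$ is essential, and (2) follows from Proposition \ref{semisimple}. Finally, $[\om|_{\fr{r}}]^j$ restricts to the non-zero class $[\om|_{\fr{i}}]^j$, which proves (3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{THM1}]
We prove the statement for any symplectic model $(\fr{g},\Lg,\om)$ of a compact manifold. If $\Lg$ has finitely many components, Proposition \ref{essential} and Theorem \ref{main} give the assertions on $\fr{s}$, $y$ and $\fr{r}$. In general we apply them to the model $\fr{g}'=\fr{s}'\ltimes\fr{r}'$ of Lemma \ref{enlarge}. As $\fr{g}$ is an ideal of $\fr{g}'$, it has the Levi decomposition $(\fr{s}'\cap\fr{g})\ltimes(\fr{r}'\cap\fr{g})$, and $\fr{s}'\cap\fr{g}$ is a sum of simple ideals of $\fr{s}'$. Properties (1) and (2) of Theorem \ref{main} therefore pass to $\fr{g}$.

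It remains to translate them into geometry. From $\om(\fr{s},\fr{r})=0$ we get $\fr{l}=\fr{z}(y)\oplus\fr{l}_{\fr{r}}$, where $\fr{l}_{\fr{r}}=\Ker(\om|_{\fr{r}})$. As $\om$ is closed, we also see that $\om|_{\fr{r}}$ is $\fr{s}$-invariant. Hence
\begin{equation}\label{invariant}
[\fr{s},\fr{l}_{\fr{r}}]\subset\fr{l}_{\fr{r}}\,.
\end{equation}
Let $\Sg\ltimes\Rg$ be the simply connected group with Lie algebra $\fr{g}$. Let $\Lg_{\Sg}$ and $\Lg_{\Rg}$ be the connected subgroups corresponding to $\fr{z}(y)$ and $\fr{l}_{\fr{r}}$. Put $\mathcal{O}=\Sg/\Lg_{\Sg}$ and $Y=\Rg/\Lg_{\Rg}$. Centralizers of elliptic elements in $\Sg$ are connected, so $\mathcal{O}$ is the adjoint orbit of $y$. By \eqref{invariant}, $\Sg$ acts on $Y$ by conjugation and fixes the origin. The map
\[
\widetilde{X}\longrightarrow\mathcal{O}\times Y\,,\qquad rs\cdot o\longmapsto(s\Lg_{\Sg},\,r\Lg_{\Rg})\,,\qquad r\in\Rg,\ s\in\Sg\,,
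\]
is an equivariant diffeomorphism. It is symplectic at the origin $o$, hence everywhere.
\end{proof}

In two common situations one of the factors disappears.

\begin{corol}\label{cor_exact}
Let $(\fr{g},\Lg,\om)$ be the model of a compact manifold.
\begin{itemize}
\item[(1)] If $\Lg$ has finitely many components and $\om$ is exact on $\fr{g}$, then $\fr{g}$ is semisimple and $\fr{l}=\fr{z}(y)$ for an elliptic element $y$. Moreover, $\fr{l}$ contains a compact Cartan subalgebra of $\fr{g}$.
\item[(2)] If $\fr{g}$ is a complex Lie algebra, for instance if the model is holomorphic symplectic, then the radical is transitive.
\end{itemize}
\end{corol}
\begin{proof}
In case (1), Theorem \ref{THM1}(3) gives $j=0$. So $\fr{r}\subset\fr{l}$, and $\fr{r}=0$. For the same reason $y$ has a non-zero component in every simple ideal. In case (2), no simple ideal of $\fr{s}$ has a compact Cartan subalgebra, so $y=0$.
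\end{proof}

\begin{example}
The Levi factor may act non-trivially on both factors. Let $D$ be an indefinite quaternion division algebra over $\mathbb{Q}$, let $\Lambda\subset D$ be an order, and let $\Gamma$ be a torsion-free subgroup of finite index in its group of units of norm one. Left multiplication by $\Sl(2,\R)$ on $D\otimes\R\cong\R^4$ preserves a linear symplectic form. The Kuga threefold
\[
(\Gamma\ltimes\Lambda)\backslash(\Sl(2,\R)\ltimes\R^4)/\SO(2)
\]
is compact. Here $\mathcal{O}$ is the hyperbolic plane and $Y=\R^4$. Flag domains with non-compact isotropy occur as well, for example $\SO(2m,2)/\U(m,1)$, see \cite{KY}.
\end{example}

\section{Symplectic symmetric spaces}\label{sec6}

To prove Theorem \ref{THM2}, we first use Theorem \ref{THM1}(3) to control the solvable factor.

\begin{lem}\label{nilpotent}
Let $\fr{r}$ be a solvable Lie algebra with an involution $\sigma$, and let $\fr{r}^{\pm}$ be the $\pm1$-eigenspaces of $\sigma$. Let $\om$ be a closed $2$-form with kernel $\fr{r}^+$ such that $(\fr{r},0,\om)$ is essential. Then $\ad x$ is nilpotent for every $x\in\fr{r}^-$.
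\end{lem}
\begin{proof}
Put $2j=\dim\fr{r}^-$. Let $\hat{\fr{r}}=\fr{r}\oplus\R z$ be the central extension with bracket $[v,w]+\om(v,w)z$. Let $\xi$ be the linear form with $\xi(\fr{r})=0$ and $\xi(z)=1$. The form $\om$ is $\sigma$-invariant, so $\sigma$ extends to $\hat{\fr{r}}$ by $\sigma z=z$.

Fix $x\in\fr{r}^-$, and let $\hat{h}$ be the semisimple part of $\ad x$ on $\hat{\fr{r}}$. It is a derivation which kills $z$ and anticommutes with $\sigma$. It induces on $\fr{r}$ the semisimple part $h$ of $\ad x$. Assume that $h\neq0$.

Consider the solvable algebra $\fr{e}=\R h\ltimes\fr{r}$. Extend $\sigma$ to it by $\sigma h=-h$, and extend $\om$ by $\om(h,v)=\xi(\hat{h}v)$ for $v\in\fr{r}$. The extended form is closed, being the cocycle of the central extension $\R\hat{h}\ltimes\hat{\fr{r}}$ of $\fr{e}$. By parity, $\om(h,\fr{r}^+)=0$. So there is $x'\in\fr{r}^-$ such that $u=h+x'$ satisfies $\om(u,\fr{r})=0$. Since also $\om(u,u)=0$, the kernel of $\om$ on $\fr{e}$ is $\fr{r}^+\oplus\R u$. Thus $\om$ still has rank $2j$, and restriction to $\fr{r}$ shows that $(\fr{e},0,\om)$ is essential.

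The kernel is a subalgebra, so $[u,\fr{r}^+]\subset\fr{r}^+\cap\fr{r}^-=0$. By parity, $\ad u$ maps $\R h\oplus\fr{r}^-$ into $\fr{r}^+$. Hence $(\ad u)^2=0$.

By Lie's theorem, the adjoint representation of $\fr{e}$ has a complex weight $\al$ with $\al(h)\neq0$. We have $\al(u)=0$ because $\ad u$ is nilpotent. Let $\chi$ be the real or the imaginary part of $\al-\al\circ\sigma$, chosen so that $\chi(h)\neq0$. It is a character of $\fr{e}$ which vanishes on $\fr{r}^+\oplus\R u$. So $\fr{i}=\Ker\chi$ is an ideal with $\fr{e}=\R h\ltimes\fr{i}$. Being a hyperplane which contains $\Ker\om$, it satisfies $\rk\om|_{\fr{i}}=2j-2$.

If $v\in\fr{r}$ and $hv=0$, then $\hat{h}v\in\R z\subset\Ker\hat{h}$. As $\hat{h}$ is semisimple, $\hat{h}v=0$, and so $\om(h,v)=0$. Thus Lemma \ref{split} applies with $\fr{f}=\R h$. It gives $k\leq j-1$ with $[\om|_{\fr{f}}]^{j-k}\neq0$. This is absurd, since $\om|_{\fr{f}}=0$.
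\end{proof}

\begin{proof}[Proof of Theorem \ref{THM2}]
Let $\fr{m}$ be a tangent space of $M$, and let $\Lg\subset\Gl(\fr{m})$ be the algebraic group preserving $\om$ and $R$. Then $M$ is locally modelled on $(\fr{g}=\fr{l}\oplus\fr{m},\Lg,\om)$, where $[v,w]=-R(v,w)$ for $v,w\in\fr{m}$. Let $\sigma$ be the involution of $\fr{g}$ with eigenspaces $\fr{l}$ and $\fr{m}$.

Apply Theorem \ref{THM1}. The $\om$-orthogonal space of $\fr{r}$ is the $\sigma$-stable subalgebra $\fr{s}\ltimes\fr{l}_{\fr{r}}$. Its Levi factors are conjugate under $\exp\ad\fr{l}_{\fr{r}}$, which preserves $\om$. By (F1) we may therefore assume that $\fr{s}$ is $\sigma$-stable. We obtain an $\om$-orthogonal decomposition $\fr{m}=\fr{m}_{\fr{s}}\oplus\fr{m}_{\fr{r}}$, where $\fr{m}_{\fr{s}}=\fr{m}\cap\fr{s}$ and $\fr{m}_{\fr{r}}=\fr{m}\cap\fr{r}$.

By \eqref{invariant}, $[\fr{m}_{\fr{s}},\fr{l}_{\fr{r}}]\subset\fr{l}_{\fr{r}}\cap\fr{m}=0$. By parity, $[\fr{m}_{\fr{s}},\fr{m}_{\fr{r}}]\subset\fr{l}_{\fr{r}}$. So $\fr{m}_{\fr{s}}$ acts by zero on both $\fr{s}$-modules $\fr{l}_{\fr{r}}$ and $\fr{r}/\fr{l}_{\fr{r}}$. Weyl's theorem on complete reducibility gives $[\fr{m}_{\fr{s}},\fr{r}]=0$. Hence the transvection algebra splits as
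\[
\fr{m}+[\fr{m},\fr{m}]=\big(\fr{m}_{\fr{s}}+[\fr{m}_{\fr{s}},\fr{m}_{\fr{s}}]\big)\oplus\big(\fr{m}_{\fr{r}}+[\fr{m}_{\fr{r}},\fr{m}_{\fr{r}}]\big)\,,
\]
and the model is a product of symplectic symmetric spaces.

The first summand is the sum of the simple ideals of $\fr{s}$ in which $y$ has a non-zero component. Each of them has a compact Cartan subalgebra fixed by $\sigma$, so each is $\sigma$-stable. Its isotropy algebra is the centralizer of an elliptic element, so the corresponding symmetric space is pseudo-Hermitian. By Theorem \ref{THM1}(3) and Lemma \ref{nilpotent}, $\fr{m}_{\fr{r}}$ lies in the nilradical of $\fr{r}$. Thus the second summand is nilpotent.
\end{proof}

\begin{example}
The nilpotent factor need not be flat. Let $q_1,p_1,q_2,p_2$ be Darboux coordinates on $\R^4$. Add to the flat connection the constant symmetric tensor $\Gamma$ defined by the cubic $C=q_1q_2^2+q_1^2p_2$. Up to a constant, $\Gamma_v$ is the linear Hamiltonian vector field of $\partial_vC$. Computing Poisson brackets, we find that $R(v,w)=[\Gamma_v,\Gamma_w]$ is a non-zero multiple of $(\dd q_1\wedge\dd q_2)\otimes q_1^2$. Each $\Gamma_v$ kills $q_1$ and maps $q_2$ into $\R q_1$, so $\nabla R=0$. The connection descends to the four-torus.
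\end{example}

Let us return to the spaces which motivated this work.

\begin{corol}\label{cor_qsH}
A compact locally symmetric qs-H manifold is either flat or locally isomorphic to one of
\[
\SO^*(2n+2)/\SO^*(2n)\U(1)\,,\qquad \SU(2+p,q)/(\SU(2)\SU(p,q)\U(1))\,.
\]
\end{corol}
\begin{proof}
By \cite[Theorem 1.2]{CG}, the other local models are of two kinds. The first is $\Sl(m+1,\Hn)/(\Gl(1,\Hn)\Sl(m,\Hn))$, which is the orbit of a hyperbolic element. The second consists of non-semisimple spaces with semisimple factor $\Sp(p+1,q)/(\Sp(1)\Sp(p,q))$, where $p+q>0$. The isotropy algebra of this factor has trivial centre, so the factor is not pseudo-Hermitian. Both kinds are excluded by Theorem \ref{THM2}.
\end{proof}

\begin{rem}
The second family has compact quotients when $pq=0$. For $n>1$, the first family has compact quotients exactly when $n=3$, by \cite{KY} and \cite[Theorem 1.4]{KMT}. Our method does not exclude incomplete compact manifolds modelled on the other members of these two families.
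\end{rem}

\section{Locally homogeneous quaternionic pseudo-K\"ahler manifolds}\label{sec7}

Let $(M^{4n},g,Q)$, $n\geq2$, be a quaternionic pseudo-K\"ahler manifold. Let $J_1,J_2,J_3$ be an admissible frame of $Q$, and put $\om_a=g(J_a\cdot,\cdot)$. Recall that the curvature of the bundle $Q$ is
\begin{equation}\label{curvQ}
F=\nu\sum_{a}\om_a\otimes J_a\,,
\end{equation}
where the constant $\nu$ is a non-zero multiple of the scalar curvature, see for example \cite{AC05}. The $n$-th power of $\sum_a\om_a\wedge\om_a$ is a volume form. Hence $p_1(Q)^n\neq0$ when $M$ is compact and $\nu\neq0$.

\begin{proof}[Proof of Theorem \ref{THM3}]
As in Section \ref{sec2}, $M$ carries a flat Cartan geometry $(P,\kappa)$ of type $(\fr{g},\Lg)$. Here $\fr{g}$ is the algebra of germs of infinitesimal automorphisms, and $\Lg$ is the linear isotropy group, which is algebraic. After passing to a finite cover, we may replace $\Lg$ by its identity component.

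Let $\rho:\fr{l}\to\fr{sp}(1)$ be the isotropy action on $Q$. The connection form of $Q$ is $\mu\circ\kappa$, for an $\Lg$-equivariant linear map $\mu=\sum_a\mu_aJ_a:\fr{g}\to\fr{sp}(1)$ which extends $\rho$. Thus $F=\dd\mu+\frac12[\mu,\mu]$. If $\rho=0$, then $Q$ is a trivial bundle, contrary to $p_1(Q)^n\neq0$. So we may assume that $\rho(\fr{l})$ is either $\R J_1$ or $\fr{sp}(1)$. Let $\Lg'\subset\Lg$ be the stabilizer of $J_1$. It has finitely many components, and $\dd\mu_1$ is an $\Lg'$-invariant form whose kernel contains $\fr{l}'$.

\smallskip
\noindent{\bf Claim 1:} {\it The compact manifold $P/\Lg'$ is locally modelled on the symplectic model $(\fr{g},\Lg',\dd\mu_1)$.}

\noindent{\it Proof.} We have to show that $\dd\mu_1$ is non-degenerate on $\fr{g}/\fr{l}'$. If $\rho(\fr{l})=\fr{sp}(1)$, then $P/\Lg'$ is the twistor space of $M$. By \eqref{curvQ} we have $\dd\mu_1=\nu\om_1-2\mu_2\wedge\mu_3$, which is non-degenerate.

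If $\rho(\fr{l})=\R J_1$, then $P/\Lg'=M$. In this case $Q$ is the sum of a trivial line bundle and an oriented plane bundle, whose Euler class is a multiple of $[\dd\mu_1]$. Thus $p_1(Q)^n$ is a multiple of $[\dd\mu_1]^{2n}$. It follows that the invariant form $(\dd\mu_1)^{2n}$ is non-zero. \hfill$\square$

\smallskip
By Corollary \ref{cor_exact}(1), $\fr{g}$ is semisimple, $\mu_1=B(y,\cdot)$ with $y\neq0$, and $\fr{l}'=\fr{z}(y)$ contains a compact Cartan subalgebra $\fr{t}$. We have $\rho=\mu_1J_1$ on $\fr{t}$. So the weights of $\fr{t}$ on $\fr{sp}(1)_{\C}$ are $0$ and $\pm\chi$, where $\chi$ is a non-zero multiple of $B(y,\cdot)$. The weights of $V=(\fr{g}/\fr{l})_{\C}$ are roots.

\smallskip
\noindent{\bf Claim 2:} {\it The weight $\chi$ is a root, and $\fr{l}_{\C}=\fr{z}(y)_{\C}\oplus\fr{g}_{\chi}\oplus\fr{g}_{-\chi}$.}

\noindent{\it Proof.} Let $\mu_{\pm}$ and $F_{\pm}$ be the components of $\mu$ and $F$ in the weight spaces of $\pm\chi$. The forms $F_{\pm}$ span the same space as $\om_2$ and $\om_3$, so they have no common kernel on $V$. In particular $\mu_{\pm}\neq0$. By equivariance, $\chi$ is then a root.

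Again by equivariance, $F_+$ can pair $\fr{g}_{\chi}$ only with vectors of weight $0$, and $F_-$ can pair it only with vectors of weight $-2\chi$. Neither weight occurs in $V$. Hence $\fr{g}_{\chi}\subset\fr{l}_{\C}$, and likewise $\fr{g}_{-\chi}\subset\fr{l}_{\C}$. These two root spaces are not in $\fr{z}(y)_{\C}$, and $\dim\fr{l}/\fr{l}'\leq2$. \hfill$\square$

\smallskip
Let $\beta$ be a weight of $V$ and let $H_{\chi}$ be the coroot of $\chi$. Then $\beta\neq\pm\chi$ and $\beta(H_{\chi})\in\{\pm1,\pm2,\pm3\}$. If $\beta(H_{\chi})=\pm2$, then $\beta\mp\chi$ is a root orthogonal to $\chi$. In that case $\fr{g}_{\beta}=[\fr{g}_{\pm\chi},\fr{g}_{\beta\mp\chi}]\subset\fr{l}_{\C}$, which is impossible. So $\beta(H_{\chi})$ is always odd, and $\exp(\pi iH_{\chi})\in\Lg$ acts as $-1$ on $V$. The tensor $\nabla R$ is $\Lg$-invariant and has odd order, so it vanishes.
\end{proof}

\end{document}
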